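\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}

\newtheorem{df}{Definition}
\newtheorem{lemma}[df]{Lemma}
\newtheorem{theorem}[df]{Theorem}
\newtheorem{corollary}[df]{Corollary}
\newtheorem{prop}[df]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[df]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\distr}{\mathrm{distr}}
\newcommand{\diag}{\mathrm{diag}}

\title[Singular spectral measures of typical processes]{Typical processes with singular spectral measure on regular trees are Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a measure on the spectrum of the $d$-regular tree is singular if and only if every weak limit of factor of i.i.d.\ processes with this spectral measure is Gaussian. The same holds for the larger class of typical processes, which can be modelled on random regular graphs. Gaussianity was known for measures consisting of a single atom. Moreover, we bound the distance of a typical process from a Gaussian one by a power of the Bhattacharyya coefficient of its spectral measure and the Kesten--McKay measure. It follows that on a random regular graph every centered vector whose spectral mass lies in a given closed set of small Lebesgue measure is locally close to Gaussian.
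\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

The covariance structure of a random process usually says little about its distribution. For processes on a regular tree that come from local algorithms, or from random regular graphs, it can determine the distribution completely. We show that this happens exactly when the spectral measure is singular, and that the process is then Gaussian.

\subsection{Typical processes}
Fix $d\geq 3$, and put $q=d-1$ and $\varrho=2\sqrt q$. Let $T_d$ be the $d$-regular tree with root $o$. By a {\it process} we mean a family $(X_v)_{v\in V(T_d)}$ of random variables or random vectors whose joint law is invariant under the automorphisms of $T_d$. A {\it factor} of $X$ is a process obtained from $X$ by a measurable equivariant rule. Factors of i.i.d.\ processes and their weak limits describe what randomized local algorithms can produce on graphs of large girth.

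We work with a larger class, introduced by \citet{BS18}. For a finite $d$-regular graph $G$ and $f: V(G)\to\R^m$, let $\distr(f,G)$ be the law of $f\circ\pi$, where $\pi:T_d\to G$ is a uniformly random covering map. Let $G_n$ be a uniformly random simple $d$-regular graph on $n$ vertices ($dn$ is even).

\begin{df}[Typical process]\label{def:typ}
A process is typical if for every weak neighborhood $\mathcal O$ of its law
\[\limsup_{n\to\infty}\Pb\big(\distr(f,G_n)\in\mathcal O\text{ for some }f\big)>0.\]
\end{df}

The usual definitions ask for probability close to one, so our results cover them. Every weak limit of factor of i.i.d.\ processes is typical. The converse fails for large $d$ \citep{GS}. The function $f$ may depend on the whole graph in an arbitrary way, so the definition contains no independence assumption.

\subsection{Spectral measures and Gaussian wave functions}
Let $A$ be the adjacency operator, and let $\nu$ be the Kesten--McKay measure, whose density is
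\[\frac{d}{2\pi}\frac{\sqrt{\varrho^2-x^2}}{d^2-x^2}\qquad(x\in[-\varrho,\varrho]).\]
A real-valued process $X$ with mean $0$ and finite variance has a {\it spectral measure} $\mu_X$, defined by
\[\E\big([A^lX]_o\,X_o\big)=\int x^l\,d\mu_X(x)\qquad(l\geq0).\]
It carries the same information as the covariance structure $c_X(v)=\E(X_oX_v)$. \citet[Theorems 2 and 4]{BV} proved that the spectral measures of factor of i.i.d.\ processes are the finite measures that are absolutely continuous with respect to $\nu$, while weak limits of such processes realize all finite measures on $[-\varrho,\varrho]$. So singular measures appear only in the limit, and one would like to know which processes carry them.

The answer is known for an atom at $\lambda$, that is, when $AX=\lambda X$. \citet{BS19} proved that such a typical process is a multiple of the Gaussian wave function of \citet{CGHV}. This answered a question of Vir\'ag, and showed that almost eigenvectors of $G_n$ are locally Gaussian. \citet{DM} extended the result to trees of finite cone type. For exact eigenvectors of $G_n$, \citet{HHY} and \citet{HHW} showed that no variance is lost in the limit, at the spectral edge and in the bulk, respectively. The latter paper also gives polynomial error bounds for the mixed fourth moments of any four bulk eigenvectors.

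These results concern a bounded number of eigenvalues, and they rest on the eigenvector equation. A process with singular continuous spectral measure satisfies no finite linear relation, and its spectral measure can have full support.

\subsection{Main results}

Whenever we speak of the spectral measure of a process, we assume that it has mean $0$ and finite variance. Gaussian processes are centered and may be degenerate. Singular always means singular with respect to $\nu$, or equivalently, to the Lebesgue measure on $[-\varrho,\varrho]$.

\begin{theorem}\label{tmain}
The following are equivalent for a finite measure $\mu$ on $[-\varrho,\varrho]$.

$(i)$ It is singular.

$(ii)$ Every typical process with spectral measure $\mu$ is Gaussian.

$(iii)$ Every weak limit of factor of i.i.d.\ processes with spectral measure $\mu$ is Gaussian.

$(iv)$ All typical processes with spectral measure $\mu$ have the same law.

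Moreover, if all coordinates of an $\R^m$-valued typical process have singular spectral measures, then they are jointly Gaussian.
\end{theorem}

We deduce this from a quantitative statement. Recall that the Bhattacharyya coefficient of two finite measures is $\gamma(\mu,\nu)=\int\sqrt{fg}\,d\kappa$, where $f$ and $g$ are their densities with respect to $\kappa=\mu+\nu$. It vanishes exactly when the measures are mutually singular.

\begin{theorem}\label{tquant}
Let $\gamma>0$, and let $X=(X^1,\dots,X^m)$ be a typical process with $\E(X^i_o)^2\leq1$ and $\gamma(\mu_{X^i},\nu)\leq\gamma$ for all $i$. For every finite linear combination $\zeta=\sum_{i,v}c_{i,v}X^i_v$ there exists $\sigma\in[0,C]$ such that
\[\sup_{|t|\leq1}\Big|\E e^{\ii t\zeta}-e^{-\sigma^2t^2/2}\Big|\leq C\gamma^{1/168}.\]
Here $C$ depends only on $d$, $m$ and the array $(c_{i,v})$.
\end{theorem}

Within the class of typical processes, this is a central limit theorem whose only hypothesis is on the covariance.

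\begin{remark}
The condition $\gamma\to0$ is necessary. For every $\mu$ with $\gamma=\gamma(\mu,\nu)>0$ we will find a typical process with spectral measure $\mu$ such that $\E e^{\ii tX_o}$ vanishes at $t=\pi/(2\gamma)$. One cannot require $\sigma^2=\E\zeta^2$ in Theorem \ref{tquant}, because a linear factor of a very sparse i.i.d.\ process has most of its variance on a rare event. We have not optimized the exponent.
\end{remark}

For finite graphs we get the following. We fix a metric for the weak topology, and write $\|f\|$ for the Euclidean norm.

\begin{theorem}\label{tfinite}
For every $m\geq1$ and $\alpha>0$ there exists $\delta>0$ such that for every closed set $E\subset\R$ of Lebesgue measure at most $\delta$ the following holds with probability tending to $1$. Whenever $f=(f^1,\dots,f^m):V(G_n)\to\R^m$ satisfies
\[\sum_vf^i(v)=0,\qquad\|f^i\|^2\leq n,\qquad\|\mathbf 1_{E^c}(A)f^i\|^2\leq\delta n\qquad(1\leq i\leq m),\]
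the law $\distr(f,G_n)$ is within distance $\alpha$ of a Gaussian process with variances at most $1$.
\end{theorem}

The theorem of \citet{BS19} is the case where $E$ is an interval. Here $\delta$ does not depend on the number of components of $E$.

\begin{remark}
Typicality cannot be replaced by invariance. Every lift of the complete graph $K_4$ has a $\pm1$-valued eigenvector with eigenvalue $-1$, which gives a two-valued process on $T_3$ with an atomic spectral measure. On $\mathbb Z=T_2$ singularity is not sufficient even for ergodic processes, as the Thue--Morse process shows. The classical result there is due to \citet{FS}: an ergodic process is Gaussian if its spectral measure is continuous and lives on a symmetrized Kronecker set.
\end{remark}

\subsection{Applications}

\subsubsection*{The singular part of a typical process}
The Lebesgue decomposition of $\mu_X$ gives a decomposition $X=X^{\rm ac}+X^{\rm s}$ into two factors of $X$. Hence Theorem \ref{tmain} says something about every typical process.

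\begin{corollary}\label{cor:dec}
Let $X$ be a typical process. All real-valued factors of $X$ with singular spectral measures are jointly Gaussian, and those with mutually singular spectral measures are independent. In particular, if $X$ is real-valued with mean $0$ and finite variance, then $X^{\rm s}$ is Gaussian.
\end{corollary}

\subsubsection*{Processes with a given marginal}
We can now determine how much singular spectrum is compatible with a given marginal. Let $\Phi$ be the standard normal distribution function.

\begin{corollary}\label{cor:mass}
\begin{enumerate}[(a)]
\item Let $F$ be a distribution function with mean $0$ and finite variance. Among typical processes with marginal $F$, the maximal total mass of the singular part of the spectral measure is
\[\Big(\int_0^1F^{-1}(u)\,\Phi^{-1}(u)\,du\Big)^2.\]
For $\pm1$-valued processes this equals $2/\pi$.
\item For every $\alpha>0$ there exists $\delta>0$ such that for every closed set $E$ of Lebesgue measure at most $\delta$, with probability tending to $1$,
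\[\|\mathbf 1_E(A)f\|^2\leq(2/\pi+\alpha)n\]
holds for all $f:V(G_n)\to[-1,1]$ with sum $0$.
\end{enumerate}
\end{corollary}

\subsubsection*{Higher moments and the $\bar d_2$-distance}
\citet{BV} asked for a spectral description of the expected products over more than two vertices, and of the powers of a process. Part $(a)$ below answers both questions for typical processes with singular spectral measure. They also bounded the $\bar d_2$-distance of two processes (the least $L^2$-distance at the root over invariant couplings) from below by the Hellinger distance $d_H=\|\sqrt f-\sqrt g\|_{L^2(\kappa)}$ of their spectral measures. Part $(b)$ shows that in our class this is an equality.

\begin{corollary}\label{cor:mom}
Let $X$ and $X'$ be typical processes with singular spectral measures.
\begin{enumerate}[(a)]
\item The moment $\E(X_{v_1}\cdots X_{v_l})$ is the sum over all pairings of $\{1,\dots,l\}$ of $\prod_{\{i,j\}}\E(X_{v_i}X_{v_j})$. If $\E X_o^2=1$ and $g(X_o)$ has mean $0$ and finite variance, then the singular part of the spectral measure of $(g(X_v))$ is $\big(\E[X_og(X_o)]\big)^2\mu_X$.
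\item $\bar d_2(X,X')=d_H(\mu_X,\mu_{X'})$.
\end{enumerate}
\end{corollary}

\subsubsection*{Outline}
We write $X$ approximately as a linear function of a vector-valued process $Y$ whose coordinates are almost eigenfunctions. The dimension of $Y$ is huge and uncontrolled, but singularity makes a certain entropy deficit of $Y$ small in total, not merely per coordinate. We then observe $Y$ through Gaussian wave noise of decreasing strength. The small deficit implies that the martingales of this observation run on almost the same clock at vertices at distance two. By the spectral gap the clock is almost deterministic, and this gives Gaussianity.

The idea of adding a Gaussian wave function and differentiating the star--edge entropy, using a weighted decomposition of the norm on a star, is due to \citet{BS19}. \citet{HHW} balance this entropy against that of a Gaussian noise with Lorentzian spectral density, as we do near $\pm\varrho$. That singular spectrum carries no entropy is a theorem of \citet{Hayes}, and Szeg\H o-type formulas on free groups are developed by \citet{Austin}. The use of martingales to study entropy deficits follows \citet{Lehec} and \citet{EM}. The new ingredients are the construction of $Y$ and the clock argument, in which no constant depends on the dimension.

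Section \ref{prel} contains preliminaries and states two propositions, which are proved in Sections \ref{sec:res} and \ref{sec:def}. Theorem \ref{tquant} is proved in Section \ref{sec:quant}, and Theorems \ref{tmain} and \ref{tfinite} in Section \ref{sec:main}. The applications and some open questions are in the last section.

\section{Preliminaries}\label{prel}

For a set $K$ of vertices we write $Y_K=(Y_v)_{v\in K}$. The distance of $v$ from $o$ is $|v|$. A {\it star} consists of a vertex and its $d$ neighbors. We put
\[r_0=\frac{d^2-\varrho^2}{dq}=\frac{(d-2)^2}{dq}>0.\]
For $\phi\in L^2(\mu_X)$, the factor $\phi(A)X$ is defined by polynomial approximation. Its spectral measure is $\phi^2\,d\mu_X$.

\subsection{Basic properties of typical processes}
An {\it approximating sequence} for $X$ is a sequence of pairs $(G,f)$ such that the number $n$ of vertices tends to infinity, $G$ has $o(n)$ cycles of each fixed length, its nontrivial eigenvalues are at most $\varrho+o(1)$ in absolute value, and $\distr(f,G)$ tends to the law of $X$.

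The conditions on the graph hold for $G_n$ with probability tending to $1$; for the eigenvalues this is the theorem of \citet{Friedman}. So if $X$ is typical, we can choose an approximating sequence inside any given events of probability tending to $1$. Consequently, {\it a property of graphs that eventually holds along every approximating sequence of a typical process holds for $G_n$ with probability not tending to $0$}.

The following facts are standard, and we recall the reasons.

\begin{lemma}\label{lem:typ}
\begin{enumerate}[(a)]
\item Weak limits and factors of typical processes are typical. If $X$ is typical and $Z$ is an independent weak limit of factor of i.i.d.\ processes, then $(X,Z)$ is typical.
\item The spectral measure of a typical process is supported on $[-\varrho,\varrho]$.
\item If $\tau$ is a real-valued integrable typical process and $|v|=2$, then $r_0\,\E|\tau_o-\E\tau_o|\leq\E|\tau_o-\tau_v|$.
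\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The statement on weak limits is immediate from the definition. Every factor is a limit in probability of factors given by continuous rules of finite radius, and such rules can be applied to $f$ on a finite graph. Let $(G,f)$ be an approximating sequence for $X$, and let $u$ be an i.i.d.\ labelling of $G$. By Chebyshev's inequality, $\distr((f,u),G)$ tends in probability to the law of $(X,U)$, where $U$ is an independent i.i.d.\ process. So $(X,U)$ is typical, and we can take factors and weak limits.

$(b)$ If $X$ is bounded, we may truncate and center $f$ in an approximating sequence. The bound $\|A^lf\|\leq(\varrho+o(1))^l\|f\|$ then gives $\|[A^lX]_o\|_2\leq\varrho^l\|X_o\|_2$ for all $l$. This inequality extends to unbounded $X$ by truncation.

$(c)$ For a centered typical process, $(b)$ gives
\[\E(X_oX_v)=\int\frac{x^2-d}{dq}\,d\mu_X\leq(1-r_0)\,\E X_o^2.\]
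Apply this to the centered indicator of $\{\tau>a\}$, and let $p=\Pb(\tau_o>a)$. The indicators at $o$ and $v$ differ with probability at least $2r_0p(1-p)$. Integrating over $a$ gives $\E|\tau_o-\tau_v|\geq r_0\E|\tau_o-\tau_o'|$, where $\tau'_o$ is an independent copy of $\tau_o$. Jensen's inequality finishes the proof.
\end{proof}

For every finite measure on $[-\varrho,\varrho]$ there is a unique Gaussian process with this spectral measure, and it is a weak limit of factor of i.i.d.\ processes \citep[Theorem 4]{BV}. For the unit atom at $\lambda$ it is the {\it Gaussian wave function} with eigenvalue $\lambda$.

\subsection{Entropy}
We write $H$ for Shannon entropy and $h$ for differential entropy. For $r\geq1$ let $S_r$ be the ball of radius $r$ around $o$, and let $E_r$ be the set of vertices within distance $r-1$ of a fixed edge. Note that $|S_r|-\frac d2|E_r|=1$. We define
\[\Sigma_r(Y)=h(Y_{S_r})-\frac d2\,h(Y_{E_r}).\]

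We will use the following first moment bound \citep[Theorems 1.5 and 2.1]{BBS}, which goes back to \citet{Bowen} in the case of free groups. Let $\chi$ be a process with finitely many values. Suppose that for every $\alpha>0$, with probability not tending to $0$, the graph $G_n$ has at least $e^{bn}$ colorings whose empirical distribution of colored $r$-balls is $\alpha$-close to that of $\chi$. Then
\begin{equation}\label{eq:first}
H(\chi_{S_r})-\frac d2\,H(\chi_{E_r})\geq b.
\end{equation}

Let $w$ be a continuous function from $[-d,d]$ to the positive definite $k\times k$ matrices. The {\it Gaussian noise with density $w$} is $Z=w^{1/2}(A)U$, where $U$ is an i.i.d.\ process of standard Gaussian vectors in $\R^k$. For a matrix polynomial $p$, the covariance matrix of $[p(A)Z]_o$ is $\int p\,w\,p^T\,d\nu$. All finite marginals of $Z$ are nondegenerate. We put
\[h_w=\frac12\int\log\det(2\pi e\,w)\,d\nu.\]

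\begin{lemma}[Entropy inequality]\label{lem:ent}
Let $X'$ be an $\R^k$-valued typical process with finite second moment, and let $Z$ be an independent Gaussian noise with density $w$. Then $Y=X'+Z$ satisfies $\Sigma_r(Y)\geq h_w$ for all $r\geq1$.
\end{lemma}

\begin{proof}
Fix positive integers $M$ and $L$. Partition $\R^k$ into the cubes of the grid $\frac1M\mathbb Z^k$ inside $[-L,L)^k$ and one remaining cell. Let $Q(x)$ be the cell of $x$, and let $p$ be the probability that $Y_o$ lies in the remaining cell.

Take an approximating sequence $(G,f)$ for $X'$. Let $z=w^{1/2}(A_G)u$, where $u$ is an i.i.d.\ standard Gaussian labelling of $G$, and let $y=f+z$. The eigenvalue distribution of $G$ tends to $\nu$, so $h(y)=n(h_w+o(1))$. Approximating $w^{1/2}$ uniformly by polynomials, we see as in Lemma \ref{lem:typ} that $\distr(y,G)$ tends to the law of $Y$ in probability.

Fix $\alpha>0$, and let $N$ be the number of colorings of $G$ whose $r$-ball statistics are $\alpha$-close to those of $Q(Y)$. Since $Y_o$ has a density, $Q(y)$ is such a coloring with probability $1-o(1)$. Hence $H(Q(y))\leq\log N+o(n)$. On the other hand,
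\[h(y)\leq H(Q(y))+\sum_vh\big(y_v\mid Q(y_v)\big).\]
Conditioned on a cube, $y_v$ has entropy at most $-k\log M$. Conditioned on the remaining cell, which has some probability $p_v$, the vector $z_v$ has second moment $O(1/p_v)$. So the entropy is then at most $\frac k2\log(K/p_v)$, where $K$ depends only on $w$. The average of the numbers $p_v$ tends to $p$, and by concavity
\[\frac1n\log N\geq h_w+(1-p)k\log M-\frac{pk}2\log\frac Kp-o(1).\]

We apply \eqref{eq:first} to $\chi=Q(Y)$ and let $L\to\infty$. This yields
\[H(\lfloor MY_{S_r}\rfloor)-\frac d2\,H(\lfloor MY_{E_r}\rfloor)-k\log M\geq h_w.\]
For a random vector $\xi\in\R^l$ with bounded density and finite second moment, $H(\lfloor M\xi\rfloor)-l\log M\to h(\xi)$ as $M\to\infty$ \citep{Renyi}. So the left hand side tends to $\Sigma_r(Y)$.
\end{proof}

\subsection{Resolutions and their deficit}

\begin{df}[Resolution]\label{def:res}
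Let $0<\eps<1$. An $\eps$-resolution is a triple $(Y,w,\Lambda)$, where $Y=X'+Z$ and $w$ are as in Lemma \ref{lem:ent}, $X'$ has mean $0$, and $\Lambda=\diag(\lambda_1,\dots,\lambda_k)$ with $|\lambda_j|\leq\varrho-\eps$. Its deficit is
\begin{equation}\label{eq:deficit}
\Delta=h\big([(A-\Lambda)Y]_o\big)-\frac12\int\log\det\big(2\pi e\,(x-\Lambda)w(x)(x-\Lambda)\big)\,d\nu(x).
\end{equation}
\end{df}

Suppose that the signals $X'$ of finitely many $\eps$-resolutions are factors of the same typical process. We can {\it concatenate} them, using independent noises and block diagonal $w$ and $\Lambda$. By the subadditivity of entropy, the deficit of the result is at most the sum of the deficits.

\begin{prop}\label{prop:res}
Let $X$ be a real-valued typical process with $\E X_o^2\leq1$ and $\gamma(\mu_X,\nu)\leq\eps^7$. There exist an $\eps$-resolution $(Y,w,\Lambda)$ whose signal is a factor of $X$, and a vector $c\in\R^k$, such that
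\[\Delta\leq C\eps^{5/4},\qquad\E(c\cdot Y_o-X_o)^2\leq C\eps^{1/4}.\]
Here $C$ depends only on $d$.
\end{prop}

\subsection{Observing a resolution through wave noise}\label{obs}
Fix an $\eps$-resolution. Let $W=(W^1,\dots,W^k)$ consist of independent Gaussian wave functions with eigenvalues $\lambda_1,\dots,\lambda_k$, independent of $Y$. We represent its covariance by unit vectors $\omega_v^j$ in a Hilbert space:
\[\langle\omega^j_u,\omega^l_v\rangle=\E(W_u^jW_v^l).\]
For a set $K$ of vertices let $\cH_K$ be the span of $\{\omega_v^j:v\in K,\ j\leq k\}$, and let $P_K$ be the orthogonal projection to it. For $a\in\R^k$ put $a\cdot\omega_v=\sum_ja^j\omega_v^j$. This vector has norm $|a|$.

We have $\sum_{y\sim o}\omega^j_y=\lambda_j\omega_o^j$. By symmetry, the vectors $n_y^j=\omega_y^j-\frac{\lambda_j}d\omega_o^j$ are orthogonal to $\omega_o^j$, they sum to zero, and
\begin{equation}\label{eq:gram}
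\langle n_y^j,n_{y'}^j\rangle=r_j\Big(\mathbf 1_{y=y'}-\frac1d\Big),\qquad r_j=\frac{d^2-\lambda_j^2}{dq}\geq r_0\qquad(y,y'\sim o).
\end{equation}

Let $B(s)$, $s\geq0$, be a Brownian motion independent of $Y$ such that $B(1)$ has the law of $W$. We observe
\[\Theta_v(s)=sY_v+B_v(s).\]
For an edge or a star $K$, let $(\cF_s^K)$ be the usual augmentation of the filtration generated by $\Theta_K$. We define the $\cH_K$-valued {\it innovation process} $\beta^K$ by
\begin{equation}\label{eq:innov}
\langle\beta^K(s),\omega_v^j\rangle=\Theta_v^j(s)-\int_0^s\E(Y_v^j\mid\cF^K_{s'})\,ds'\qquad(v\in K,\ j\leq k).
\end{equation}
For the star of $o$ this requires the right hand side to satisfy the eigenvector equation at $o$. It does, because $[(A-\Lambda)\Theta(s)]_o=s[(A-\Lambda)Y]_o$, so that $[(A-\Lambda)Y]_o$ is known at all positive times. The right hand side of \eqref{eq:innov} is a continuous martingale with the same quadratic covariation as $B_K$. By L\'evy's characterization, $\beta^K$ is a standard Brownian motion in $\cH_K$ for the filtration $(\cF^K_s)$.

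Let $e$ be an edge. Then $B_e$ is nondegenerate, and $Y_e=\lim_{s\to\infty}\Theta_e(s)/s$. By the theorem of \citet{FKK}, every square integrable martingale of the filtration $(\cF_s^e)$ is a constant plus a stochastic integral with respect to the innovation process. So for every square integrable function $\psi$ of $Y_e$ there is a unique $(\cF^e_s)$-predictable process $D^e\psi$, with values in $\cH_e$, such that
\begin{equation}\label{eq:rep}
\psi=\E\psi+\int_0^\infty\langle D^e\psi,d\beta^e\rangle,\qquad\E\int_0^\infty\|D^e\psi\|^2ds=\mathrm{Var}\,\psi.
\end{equation}

Finally, let $\hat Y$ be the {\it Markov approximation} of $Y$. This is the process that has the same law as $Y$ on every star, and in which the two sides of each edge $e$ are conditionally independent given $\hat Y_e$.

\begin{prop}\label{prop:def}
Let $(Y,w,\Lambda)$ be an $\eps$-resolution. Then $\Delta\geq0$, and the following hold.
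\begin{enumerate}[(a)]
\item For $R\geq1$, the total variation distance of the laws of $Y_{S_R}$ and $\hat Y_{S_R}$ is at most $C\sqrt\Delta$, where $C$ depends only on $d$ and $R$.
\item If $e$ is an edge of the star $S$, and $\psi$ is a square integrable function of $Y_e$, then
\[\E\Big|\psi-\E\psi-\int_0^\infty\langle D^e\psi,d\beta^S\rangle\Big|\leq\sqrt{4\varrho\Delta/\eps}\ \|\psi\|_2.\]
\end{enumerate}
\end{prop}

Part $(b)$ says that the representations \eqref{eq:rep} on the $d$ edges of a star are almost driven by a single Brownian motion. Neither bound involves $k$.

\section{Proof of Proposition \ref{prop:res}}\label{sec:res}

Write $\mu=\mu_X$ and $J=[-\varrho+2\eps,\varrho-2\eps]$. By Lemma \ref{lem:typ} $(b)$,
\[X=\mathbf 1_{[-\varrho,-\varrho+2\eps)}(A)X+\mathbf 1_J(A)X+\mathbf 1_{(\varrho-2\eps,\varrho]}(A)X.\]
It is enough to find a resolution with the required bounds for each of the three terms, and to concatenate them. We will bound the first term of \eqref{eq:deficit} by the entropy of a Gaussian vector with larger covariance matrix.

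\subsubsection*{The ends of the spectrum}
We treat the right end; the left one is symmetric. Let $k=1$, $c=1$, $\lambda=\varrho-\eps$, and
\[X'=\mathbf 1_{(\varrho-2\eps,\varrho]}(A)X,\qquad w(x)=\frac{\eps^{3/4}}{(x-\lambda)^2+\eps^2}.\]
The density of $\nu$ is at most $C\sqrt{\varrho-x}$. Substituting $x=\varrho-\eps u$ we get
\[\E(Y_o-X'_o)^2=\int w\,d\nu\leq C\eps^{1/4}\int_0^\infty\frac{\sqrt u\,du}{(u-1)^2+1}\leq C\eps^{1/4}.\]
The variance of $[(A-\lambda)Y]_o$ is at most $\eps^2+\eps^{3/4}$. The same substitution gives
\[2\Delta\leq\log(1+\eps^{5/4})+\int\log\Big(1+\frac{\eps^2}{(x-\lambda)^2}\Big)d\nu\leq\eps^{5/4}+C\eps^{3/2}.\]

\subsubsection*{The bulk}
Let $f,g$ be the densities of $\mu,\nu$ with respect to $\kappa=\mu+\nu$, and let $E=\{f>g\}$. Then
\[\mu(E^c)+\nu(E)=\int\min(f,g)\,d\kappa\leq\gamma(\mu,\nu)\leq\eps^7.\]
Approximating $\mathbf 1_{E\cap J}$ in $L^2(\kappa)$, we find a smooth function $\psi$ with compact support in $(-\varrho+\eps,\varrho-\eps)$ such that
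\begin{equation}\label{eq:psi}
\int_J(1-\psi)^2\,d\mu+\int\psi^2\,d\nu<2\eps^7.
\end{equation}

Let $N$ be a large integer. We index the coordinates by the integers $j$ with $|j/N|\leq\varrho-\eps$, let $k$ be their number, and put
\[\lambda_j=\frac jN,\qquad\phi_j(x)=\frac{\sin\pi(Nx-j)}{\pi(Nx-j)},\qquad c_j=\psi(\lambda_j).\]
The cardinal series $c\cdot\phi=\sum_jc_j\phi_j$ tends to $\psi$ uniformly as $N\to\infty$. Indeed, by Poisson summation its Fourier transform is the $2\pi N$-periodization of $\hat\psi$ restricted to $[-\pi N,\pi N]$, which tends to $\hat\psi$ in $L^1$. We fix $N$ so large that \eqref{eq:psi} holds with $c\cdot\phi$ in place of $\psi$.

The reason for this choice of $\phi$ is that all coordinates violate their eigenvector equations by multiples of the same function:
\begin{equation}\label{eq:rankone}
(x-\Lambda)\phi(x)=\sin(\pi Nx)\,b,\qquad\text{where }b_j=\frac{(-1)^j}{\pi N}.
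\end{equation}
With small $\alpha,\alpha'>0$ to be chosen, let $X'=(\mathbf 1_J\phi)(A)X$ and
\[w(x)=\frac{\eps^{-2}}{\sin^2(\pi Nx)+\eps^4}\,\phi(x)\phi(x)^T+\alpha\,\diag\Big(\frac1{(x-\lambda_j)^2+\alpha'}\Big).\]
By \eqref{eq:psi}, the mean square error of $c\cdot Y_o$ as an approximation of $[\mathbf 1_J(A)X]_o$ is
\begin{equation}\label{eq:error}
\int_J(1-c\cdot\phi)^2\,d\mu+\int c^Twc\,d\nu\leq2\eps+\alpha|c|^2/\alpha'.
\end{equation}

To bound the deficit, put
\[\theta=\frac{\sin^2(\pi Nx)}{\sin^2(\pi Nx)+\eps^4},\qquad\theta_j=\frac{(x-\lambda_j)^2}{(x-\lambda_j)^2+\alpha'}.\]
These functions take values in $[0,1]$, and by \eqref{eq:rankone}
\[(x-\Lambda)w(x)(x-\Lambda)=\eps^{-2}\theta\,bb^T+\alpha\,\diag(\theta_j).\]
By the formula for the determinant of a rank one perturbation, this matrix has determinant at least $\alpha^{k-1}\eps^{-2}|b|^2\,\theta\prod_j\theta_j$. The covariance matrix of $[(A-\Lambda)Y]_o$ is at most $(1+\eps^{-2})bb^T+\alpha\,\mathrm{Id}$, which has determinant $\alpha^{k-1}(\alpha+(1+\eps^{-2})|b|^2)$. Therefore
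\[2\Delta\leq\log\Big(1+\eps^2+\frac{\alpha\eps^2}{|b|^2}\Big)-\int\log\theta\,d\nu-\sum_j\int\log\theta_j\,d\nu.\]
The density of $\nu$ is bounded, $|\sin\pi u|\geq2\,\mathrm{dist}(u,\mathbb Z)$, and $\int_\R\log(1+a^2/u^2)\,du=2\pi a$ for $a>0$. Hence $-\int\log\theta\,d\nu\leq C\eps^2$, uniformly in $N$. Now choose $\alpha'$ so that the last sum contributes at most $\eps^2$. Then choose $\alpha\leq|b|^2$ so that \eqref{eq:error} is at most $3\eps$. We get $\Delta\leq C\eps^2$, which completes the proof.\qed

\section{Proof of Proposition \ref{prop:def}}\label{sec:def}

Let $Y^t=Y+\sqrt t\,W$. For a finite set $K$, the vector $Y^t_K$ is the sum of a square integrable vector and an independent nondegenerate Gaussian vector. So it has a smooth positive density $p_K^t$ with finite entropy and Fisher information. We encode its score in the random vector
\[u^K=u^K(t)=\sum_{v\in K}\sum_j\big(\partial_{v,j}\log p_K^t\big)(Y_K^t)\;\omega_v^j\in\cH_K.\]
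Let $S$ be the star of $o$, and let $e=\{o,y\}$ be one of its edges. We need three standard identities, all obtained by integration by parts. They are de Bruijn's identity, the formula for the score of a marginal, and Tweedie's formula:
\begin{gather}
\frac d{dt}h(Y^t_K)=\frac12\,\E\|u^K\|^2,\qquad\E(u^S\mid Y^t_e)=u^e,\label{eq:bruijn}\\
\E(Y_v^j\mid Y^t_K)=(Y^t)_v^j+t\,\langle u^K,\omega_v^j\rangle\qquad(v\in K).\label{eq:tweedie}
\end{gather}

\begin{lemma}[Entropy production]\label{lem:prod}
We have
\[\Sigma_1(Y)+\frac\eps{4\varrho}\int_0^\infty\E\|P_eu^S-u^e\|^2\,dt\leq h_w+\Delta.\]
\end{lemma}

\begin{proof}
For a vector $z$ of the Hilbert space write $z_v^j=\langle z,\omega_v^j\rangle$. To the directed edge $(o,y)$ we assign the quadratic form
\[F_{oy}(z)=\sum_j\frac d{d^2-\lambda_j^2}\Big((z_o^j)^2-\lambda_jz_o^jz_y^j+q(z_y^j)^2\Big).\]
Using $\langle\omega_o^j,\omega_y^j\rangle=\lambda_j/d$, the relation $\sum_{y\sim o}z_y^j=\lambda_jz_o^j$ and \eqref{eq:gram}, we obtain
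\begin{align*}
F_{oy}(z)+F_{yo}(z)&=\sum_j\frac{d}{d^2-\lambda_j^2}\Big(d(z_o^j)^2-2\lambda_jz_o^jz_y^j+d(z_y^j)^2\Big)=\|P_ez\|^2,\\
\sum_{y\sim o}F_{oy}(z)&=\sum_j\Big((z_o^j)^2+\frac1{r_j}\sum_{y\sim o}\langle z,n_y^j\rangle^2\Big)=\|P_Sz\|^2.
\end{align*}
For $|\lambda|\leq\varrho-\eps$ we have $a^2-\lambda ab+qb^2\geq\frac\eps\varrho(a^2+b^2)$ and $da^2-2\lambda ab+db^2\leq2d(a^2+b^2)$. Hence
\[F_{oy}(z)\geq\frac\eps{2d\varrho}\|P_ez\|^2.\]

By invariance, $\E\|u^S\|^2=d\,\E F_{oy}(u^S)$ and $\E\|u^e\|^2=2\,\E F_{oy}(u^e)$. The two identities in \eqref{eq:bruijn} now give
\begin{align*}
\frac d{dt}\Sigma_1(Y^t)&=\frac d2\big(\E F_{oy}(u^S)-\E F_{oy}(u^e)\big)=\frac d2\,\E F_{oy}(u^S-u^e)\\&\geq\frac\eps{4\varrho}\,\E\|P_eu^S-u^e\|^2.
\end{align*}

It remains to show that $\limsup_{t\to\infty}\Sigma_1(Y^t)\leq h_w+\Delta$. The vector $I=[(A-\Lambda)Y^t]_o$ does not depend on $t$. Let $S'$ be the star with one leaf removed. The linear map $Y_S^t\mapsto(Y^t_{S'},I)$ preserves volume, and $W_{S'}$ is nondegenerate. So, as $t\to\infty$,
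\[h(Y_S^t)\leq h(I)+h(\sqrt t\,W_{S'})+o(1),\qquad h(Y_e^t)\geq h(\sqrt t\,W_e).\]
By \eqref{eq:gram}, the covariance matrices of $W^j_{S'}$ and $W^j_e$ have determinants $r_j^q/d$ and $qr_j/d$. Their dimensions are $d$ and $2$, so the terms $\log(2\pi et)$ cancel in $\Sigma_1$. We get
\begin{equation}\label{eq:limit}
\limsup_{t\to\infty}\Sigma_1(Y^t)\leq h(I)+\sum_j\Big(\frac{d-2}4\log(d^2-\lambda_j^2)-\frac q2\log q\Big).
\end{equation}

For complex $z$ with $0<|z|<q^{-1/2}$, the Stieltjes transform of $\nu$ is given by $\int(qz+z^{-1}-x)^{-1}d\nu(x)=z/(1-z^2)$. Integrating in $z$ yields
\[\int\log|qz+z^{-1}-x|\,d\nu(x)=-\log|z|-\frac{d-2}2\log|1-z^2|.\]
By continuity this holds for $|z|=q^{-1/2}$ as well. There $\lambda=qz+z^{-1}$ ranges over $[-\varrho,\varrho]$, and $|1-z^2|^2=(d^2-\lambda^2)/q^2$. Thus the $j$th term of the sum in \eqref{eq:limit} equals $-\int\log|x-\lambda_j|\,d\nu$. By \eqref{eq:deficit}, the right hand side of \eqref{eq:limit} is $h_w+\Delta$.
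\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:def}}]
Lemmas \ref{lem:ent} and \ref{lem:prod} together give $\Delta\geq0$ and
\begin{equation}\label{eq:squeeze}
\Sigma_1(Y)-\Sigma_R(Y)\leq\Delta,\qquad\int_0^\infty\E\|P_eu^S-u^e\|^2\,dt\leq\frac{4\varrho\Delta}\eps.
\end{equation}

$(a)$ The set $E_{r+1}$ is the union of two copies of $S_r$ that intersect in $E_r$. The set $S_{r+1}$ is the union of $d$ copies of $E_{r+1}$, any two of which intersect in $S_r$. By submodularity, the numbers
\begin{align*}
a_r&=2h(Y_{S_r})-h(Y_{E_r})-h(Y_{E_{r+1}}),\\
b_r&=d\,h(Y_{E_{r+1}})-q\,h(Y_{S_r})-h(Y_{S_{r+1}})
\end{align*}
are nonnegative. Moreover, $\Sigma_r(Y)-\Sigma_{r+1}(Y)=\frac d2a_r+b_r$, so all of them are at most $\Delta$. The corresponding numbers for $\hat Y$ vanish, and $Y$ and $\hat Y$ have the same entropies on $S_1$ and $E_1$. Induction on $r$ gives $h(\hat Y_{S_R})-h(Y_{S_R})\leq C\Delta$.

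The logarithm of the density of $\hat Y_{S_R}$ is a sum of functions of single stars and edges, so it has the same expectation under the two laws. Hence the last difference of entropies is the relative entropy of $Y_{S_R}$ with respect to $\hat Y_{S_R}$. We conclude by Pinsker's inequality.

$(b)$ By \eqref{eq:innov} we have $d\beta^e=P_e\,d\beta^S+V(s)\,ds$, where $V(s)\in\cH_e$ is given by
\[\langle V(s),\omega_v^j\rangle=\E(Y_v^j\mid\cF_s^S)-\E(Y_v^j\mid\cF_s^e)\qquad(v\in e).\]
The bridge $(\Theta(s')-\frac{s'}s\Theta(s))_{s'\leq s}$ is independent of $(Y,\Theta(s))$. So conditioning on $\cF^K_s$ here is the same as conditioning on $\Theta_K(s)/s$. The pair $(Y,\Theta(s)/s)$ has the law of $(Y,Y^t)$ with $t=1/s$. By \eqref{eq:tweedie}, $V(s)$ has the law of $t(P_eu^S-u^e)$. Changing variables in \eqref{eq:squeeze} we get
\[\E\int_0^\infty\|V(s)\|^2\,ds\leq4\varrho\Delta/\eps.\]
Since $\cF_s^e\subseteq\cF_s^S$, we may substitute the formula for $d\beta^e$ into \eqref{eq:rep}:
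\[\psi-\E\psi-\int_0^\infty\langle D^e\psi,d\beta^S\rangle=\int_0^\infty\langle D^e\psi,V\rangle\,ds.\]
The statement follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{tquant}}\label{sec:quant}

We may assume that $\gamma<1$. Put $\eps=\gamma^{1/7}$ and $\eta=\eps^{1/24}=\gamma^{1/168}$. Choose $R\geq1$ such that $\zeta$ involves only vertices of $S_R$. In this section $C$ depends only on $d$, $m$ and $(c_{i,v})$.

\subsubsection*{Decomposition into star sums}
Let $\cP_l$ be the vector space of formal expressions $\xi=\sum_ip_i(A)X^i$ with polynomials $p_i$ of degree at most $l$. Each of them defines a process. A {\it star sum} at a vertex $u$ with neighbors $y_1,\dots,y_d$ is an expression
\begin{equation}\label{eq:starsum}
\zeta_u=\xi_u^{(0)}+\sum_{i=1}^d\xi_{y_i}^{(i)},\qquad\xi^{(0)},\dots,\xi^{(d)}\in\cP_{R-1}.
\end{equation}
For $u\neq o$ we let $y_1$ be the parent of $u$. We call the star sum {\it balanced} if $\xi^{(0)}=\xi^{(1)}=0$ and $\sum_i\xi^{(i)}=0$. For a child $y$ of $u\neq o$ we have
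\[\xi_y=\frac1q\big([A\xi]_u-\xi_{y_1}\big)+\frac1q\sum_{i=2}^d(\xi_y-\xi_{y_i}),\]
and the last term is balanced. We apply this identity to all terms of $\zeta$ at depth $R$, then at depth $R-1$, and so on down to depth $2$. This gives
\begin{equation}\label{eq:decomp}
\zeta=\sum_{|u|<R}\zeta_u,
\end{equation}
where $\zeta_u$ is a star sum at $u$, balanced if $u\neq o$. All expressions $\xi$ used below have coefficients bounded by $C$.

\subsubsection*{The resolution}
For $l\leq R$, the spectral measure of $d^{-l}A^lX^i$ is at most $\mu_{X^i}$. We apply Proposition \ref{prop:res} to each of these processes and concatenate. We obtain an $\eps$-resolution $(Y,w,\Lambda)$ with $\Delta\leq C\eps^{5/4}$. We also obtain a linear map $\xi\mapsto\tilde\xi$ on $\cP_R$ such that $\tilde\xi_v$ is a linear function of $Y_v$, the same for all $v$, and
\begin{equation}\label{eq:tilde}
\|\tilde\xi_v-\xi_v\|_2\leq C\eps^{1/8}=C\eta^3.
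\end{equation}
We define $\tilde\zeta_u$ by putting tildes on the terms of \eqref{eq:starsum}. The constant in Proposition \ref{prop:def} $(b)$ is also at most $C\eta^3$.

We use the notation of Subsection \ref{obs}. For random variables, $\psi\approx\psi'$ means $\E|\psi-\psi'|\leq C\eta$. For random functions of the time $s$, with values in a Euclidean or Hilbert space, $D\approx D'$ means
\[\E\Big(\int_0^\infty\|D(s)-D'(s)\|^2\,ds\Big)^{1/2}\leq C\eta.\]

\begin{lemma}[Linear relations pass to the integrands]\label{lem:rel}
Let $e_1,\dots,e_d$ be the edges of a star $S$, and let $\psi_i$ be a centered function of $Y_{e_i}$ with $\|\psi_i\|_2\leq C$. If $\|\sum_i\psi_i\|_1\leq C\eta^3$, then $\sum_iD^{e_i}\psi_i\approx0$.
\end{lemma}

\begin{proof}
Let $N=\int_0^\infty\langle\sum_iD^{e_i}\psi_i,d\beta^S\rangle$. We have $\|N\|_2\leq C$ by \eqref{eq:rep}, and $\|N\|_1\leq C\eta^3$ by Proposition \ref{prop:def} $(b)$. Hence $\|N\|_{3/2}\leq\|N\|_1^{1/3}\|N\|_2^{2/3}\leq C\eta$. The Burkholder--Davis--Gundy and Doob inequalities in $L^{3/2}$ give the statement.
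\end{proof}

For $\xi\in\cP_R$ and a vertex $v$ we define an $\R^k$-valued random function of time by
\[a_v^j(\xi)=\frac1d\sum_{e\ni v}\langle D^e\tilde\xi_v,\omega_v^j\rangle.\]
It is linear in $\xi$. By the uniqueness in \eqref{eq:rep}, it is an equivariant function of $(Y,B)$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item If $\xi\in\cP_R$ and $v\in e$, then $D^e\tilde\xi_v\approx a_v(\xi)\cdot\omega_v$.
\item If $\xi\in\cP_{R-1}$ and $y,y'$ are at distance $2$, then $a_y(\xi)\approx a_{y'}(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Let $e'$ be another edge at $v$. Since $\tilde\xi_v$ is a function of $Y_e$ and also of $Y_{e'}$, Lemma \ref{lem:rel} gives $D^e\tilde\xi_v\approx D^{e'}\tilde\xi_v$. By \eqref{eq:gram}, the inner product of unit vectors of $\cH_e\ominus\cH_{\{v\}}$ and $\cH_{e'}\ominus\cH_{\{v\}}$ is at most $1/q\leq1/2$. Hence
\[\|z-P_{\{v\}}z\|^2\leq2\|z-z'\|^2\qquad(z\in\cH_e,\ z'\in\cH_{e'}).\]
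So $D^e\tilde\xi_v\approx P_{\{v\}}D^e\tilde\xi_v\approx P_{\{v\}}D^{e'}\tilde\xi_v$. The average of these projections over all edges at $v$ is $a_v(\xi)\cdot\omega_v$.

$(b)$ We may assume that $o$ is the common neighbor of $y$ and $y'$. By \eqref{eq:tilde}, the variable $\sum_{v\sim o}\tilde\xi_v-\widetilde{(A\xi)}_o$ has $L^2$-norm at most $C\eta^3$. Lemma \ref{lem:rel} and part $(a)$ give
\[z:=\sum_{v\sim o}a_v(\xi)\cdot\omega_v-a_o(A\xi)\cdot\omega_o\approx0.\]
By \eqref{eq:gram}, $\langle z,\omega_y^j-\omega_{y'}^j\rangle=r_j\big(a_y^j(\xi)-a_{y'}^j(\xi)\big)$. The vectors $\omega_y^j-\omega_{y'}^j$ are orthogonal for different $j$ and have norm at most $2$. Therefore $|a_y(\xi)-a_{y'}(\xi)|\leq2\|z\|/r_0$.
\end{proof}

\begin{lemma}[Star sums are almost Gaussian]\label{lem:star}
For each star sum $\zeta_u$ in \eqref{eq:decomp} there exists $\sigma_u\in[0,C]$ such that
\[\Big|\E\big(e^{\ii t\tilde\zeta_u}\psi\big)-e^{-\sigma_u^2t^2/2}\,\E\psi\Big|\leq C\eta\qquad(|t|\leq1)\]
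holds for $\psi=1$. If $u\neq o$, then it holds for every complex function $\psi$ of $(Y_u,Y_{y_1})$ with $|\psi|\leq1$.
\end{lemma}

\begin{proof}
We keep the expressions $\xi^{(i)}$ of \eqref{eq:starsum} fixed, and define a clock at every vertex. For a vertex $v$ with neighbors $v_1,\dots,v_d$ let $\bar a_v=\frac1d\sum_ia_{v_i}$, and put
\[\Gamma_v=a_v(\xi^{(0)})\cdot\omega_v+\sum_{i=1}^d\bar a_v(\xi^{(i)})\cdot\omega_{v_i},\qquad\tau_v=\Big(\int_0^\infty\|\Gamma_v\|^2\,ds\Big)^{1/2}.\]
The Gram matrix of the vectors $\omega$ on a star depends neither on the star nor on the order of its leaves. So $\tau_v$ is a fixed seminorm of the $d+1$ functions $a_v(\xi^{(0)}),\bar a_v(\xi^{(1)}),\dots,\bar a_v(\xi^{(d)})$, bounded by the sum of their $L^2(ds)$-norms. In particular, $\tau$ is an equivariant function of $(Y,B)$, and $\sigma_u:=\E\tau_u\leq C$ by \eqref{eq:rep}.

Let $v,v'$ be at distance $2$, with common neighbor $y$. By Lemma \ref{lem:local} $(b)$ we have $a_v\approx a_{v'}$ and $\bar a_v\approx a_y\approx\bar a_{v'}$ for each $\xi^{(i)}$. Hence $\tau_v\approx\tau_{v'}$.

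The process $\tau$ is typical. Indeed, $(Y,B(s_1),\dots,B(s_l))$ is typical by Lemma \ref{lem:typ} $(a)$, because the increments of $B$ consist of independent multiples of Gaussian wave functions. The conditional expectation of $\tau$ given this process is a factor of it, and it tends to $\tau$ in $L^1$ as the times exhaust the positive rationals. So Lemma \ref{lem:typ} $(c)$ applies, and gives
\begin{equation}\label{eq:clock}
\tau_u\approx\sigma_u.
\end{equation}

Let $S$ be the star of $u$, let $e_i=\{u,y_i\}$, and let
\[D=D^{e_1}\tilde\xi_u^{(0)}+\sum_{i=1}^dD^{e_i}\tilde\xi_{y_i}^{(i)}.\]
This process is $(\cF^S_s)$-predictable. We have $D\approx\Gamma_u$ by Lemma \ref{lem:local}, and $\int_0^\infty\langle D,d\beta^S\rangle\approx\tilde\zeta_u$ by Proposition \ref{prop:def} $(b)$.

If $u\neq o$, then $\Gamma_u$ is a combination of the vectors $\omega^j_{y_2},\dots,\omega^j_{y_d}$ with coefficients summing to zero for each $j$. Hence $P_{e_1}\Gamma_u=0$ and $P_{e_1}D\approx0$. In this case we replace $D$ by $D-P_{e_1}D$. Both approximations above remain true, the second by the Burkholder--Davis--Gundy inequality in $L^1$.

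The continuous martingale $M_s=\int_0^s\langle D,d\beta^S\rangle$ thus satisfies $M_\infty\approx\tilde\zeta_u$. By \eqref{eq:clock}, its quadratic variation satisfies $[M]_\infty^{1/2}\approx\sigma_u$. Let $T$ be the first time when $[M]$ reaches $(\sigma_u+1)^2$. Then $\Pb(T<\infty)\leq C\eta$. The variable
\[\mathcal E=\exp\big(\ii tM_T+t^2[M]_T/2\big)\]
is the terminal value of a martingale that starts from $1$ and is bounded by $C$. Moreover,
\[\mathcal E\approx\exp\big(\ii t\tilde\zeta_u+\sigma_u^2t^2/2\big).\]
Since $\E\mathcal E=1$, this proves the statement for $\psi=1$.

Let $u\neq o$. Then $\mathcal E-1$ is a stochastic integral with respect to $\beta^S$ whose integrand is a scalar multiple of $D$, hence orthogonal to $\cH_{e_1}$. The integrand $D^{e_1}\psi$, defined through the real and imaginary parts, lies in the complexification of $\cH_{e_1}$. By It\^o's isometry,
\[\E\Big(\mathcal E\int_0^\infty\langle D^{e_1}\psi,d\beta^S\rangle\Big)=0.\]
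Proposition \ref{prop:def} $(b)$ now gives $|\E(\mathcal E\psi)-\E\psi|\leq C\eta^3$, which finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{tquant}}]
We remove the terms of \eqref{eq:decomp} one by one, in order of decreasing depth. Let $\zeta_u$, $u\neq o$, be the next term, and let $\zeta'$ be the sum of the terms that remain after it. Let $e$ be the edge between $u$ and its parent. The variable $\tilde\zeta_u$ depends on the values of $Y$ at the children of $u$, while $\tilde\zeta'$ involves no strict descendant of $u$. So under the law of $\hat Y$ they are conditionally independent given the values on $e$.

Denote expectation under this law by $\hat\E$, and let $\psi=\hat\E(e^{\ii t\tilde\zeta'}\mid Y_e)$. Since the two laws agree on the star of $u$,
\[\hat\E e^{\ii t(\tilde\zeta_u+\tilde\zeta')}=\E\big(e^{\ii t\tilde\zeta_u}\psi\big),\qquad\hat\E e^{\ii t\tilde\zeta'}=\E\psi.\]
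By Proposition \ref{prop:def} $(a)$, we may replace $\hat\E$ by $\E$ on the left hand sides at a cost of $C\sqrt\Delta\leq C\eta$. Lemma \ref{lem:star} then gives
\[\Big|\E e^{\ii t(\tilde\zeta_u+\tilde\zeta')}-e^{-\sigma_u^2t^2/2}\,\E e^{\ii t\tilde\zeta'}\Big|\leq C\eta.\]
After boundedly many steps only $\zeta_o$ is left, and we apply Lemma \ref{lem:star} with $\psi=1$. In view of \eqref{eq:tilde}, the theorem follows with $\sigma^2=\sum_{|u|<R}\sigma_u^2$.
\end{proof}

\section{Proof of Theorems \ref{tmain} and \ref{tfinite}}\label{sec:main}

\begin{lemma}\label{lem:limit}
Let $X^{(l)}$ be $\R^m$-valued processes that satisfy the assumptions of Theorem \ref{tquant} with $\gamma_l\to0$. Then every weak limit point of this sequence is Gaussian, with variances at most $1$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a finite linear combination of the values of the limit, and let $K>0$. We apply Theorem \ref{tquant} with the coefficients of $K\zeta$, and pass to a subsequence along which $\sigma$ converges. It follows that the characteristic function of $\zeta$ agrees on $[-K,K]$ with that of a centered Gaussian variable. Since $K$ is arbitrary, $\zeta$ is Gaussian. The bound on the variances follows from Fatou's lemma.
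\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{tmain}}]
The implication $(i)\Rightarrow(ii)$ and the last statement of the theorem follow, after scaling, from Lemma \ref{lem:limit} applied to a constant sequence.

$(ii)\Rightarrow(iii)$ holds by Lemma \ref{lem:typ} $(a)$. We have $(ii)\Leftrightarrow(iv)$, because there is exactly one Gaussian process with spectral measure $\mu$, and it is typical.

$(iii)\Rightarrow(i)$ Write $d\mu=g\,d\nu+d\mu^{\rm s}$ with $\mu^{\rm s}$ singular, and suppose that $\gamma=\gamma(\mu,\nu)=\int\sqrt g\,d\nu$ is positive. Let $U$ be an i.i.d.\ process of uniform signs. Let $X$ be the sum of $\sqrt g(A)U$ and an independent Gaussian process with spectral measure $\mu^{\rm s}$. This is a weak limit of factor of i.i.d.\ processes, and its spectral measure is $\mu$. The coefficient of $U_o$ in $X_o$ is $\int\sqrt g\,d\nu=\gamma$, so $X_o-\gamma U_o$ is independent of $U_o$. Hence the characteristic function of $X_o$ vanishes at $\pi/(2\gamma)$, and $X$ is not Gaussian.
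\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{tfinite}}]
Let $\mathcal K$ be the set of laws of $\R^m$-valued processes whose coordinates have mean $0$ and variance at most $1$. It is weakly compact. Suppose that the statement fails for $m$ and $\alpha$. Then for every $\delta>0$ there is a closed set $E$ of measure at most $\delta$ such that, with probability not tending to $0$, the graph $G_n$ has a function $f$ violating the statement. We call such functions bad.

By compactness, there is a point of $\mathcal K$ such that each of its neighborhoods contains $\distr(f,G_n)$ for some bad $f$ with probability not tending to $0$. This point is the law of a typical process $X=X^{(\delta)}$, at distance at least $\alpha$ from all Gaussian laws in $\mathcal K$. For a polynomial $p$, Fatou's lemma along a sequence of bad functions gives
\[\int p^2\,d\mu_{X^i}\leq\liminf\frac1n\|p(A)f^i\|^2\leq\sup_{E\cap[-d,d]}p^2+\delta\sup_{[-d,d]}p^2.\]
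This extends to continuous $p$. Taking $p(x)=\min(1,K\,\mathrm{dist}(x,E))$ and letting $K\to\infty$, we get $\mu_{X^i}(E^c)\leq\delta$. By the Cauchy--Schwarz inequality,
\[\gamma(\mu_{X^i},\nu)\leq\sqrt{\nu(E)}+\sqrt{\mu_{X^i}(E^c)}\leq C\sqrt\delta.\]
By Lemma \ref{lem:limit}, every limit point of $X^{(\delta)}$ as $\delta\to0$ is a Gaussian law in $\mathcal K$. This is a contradiction.
\end{proof}

\section{Applications}

We use the following fact \citep[Proposition 9 $(b)$]{BV}: if $(X,X')$ is an invariant pair and $\mu_X$, $\mu_{X'}$ are mutually singular, then $\E(X_oX'_o)=0$. Since the sum over a sphere is a polynomial of $A$, it follows by invariance that
\begin{equation}\label{eq:orth}
\E(X_uX'_v)=0\qquad(u,v\in V(T_d)).
\end{equation}

\subsection{The singular part of a typical process}
\begin{proof}[Proof of Corollary \ref{cor:dec}]
Finitely many factors of $X$ together form a typical process, by Lemma \ref{lem:typ} $(a)$. If their spectral measures are singular, they are jointly Gaussian by Theorem \ref{tmain}. Independence then follows from \eqref{eq:orth}. Finally, $X^{\rm s}=\mathbf 1_E(A)X$, where $E$ is a $\nu$-null set carrying the singular part of $\mu_X$. So $X^{\rm s}$ is one of these factors.
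\end{proof}

\subsection{Processes with a given marginal}
\begin{proof}[Proof of Corollary \ref{cor:mass}]
$(a)$ Let $b=\int_0^1F^{-1}\Phi^{-1}$. By the rearrangement inequality, $b$ is the largest possible covariance of a variable with distribution $F$ and a standard normal variable. Let $\sigma^2$ be the mass of the singular part of $\mu_X$. By Corollary \ref{cor:dec}, $X_o^{\rm s}$ is normal with variance $\sigma^2$. Hence $\sigma^2=\E(X_oX_o^{\rm s})\leq\sigma b$.

For the other direction, let $W$ be the Gaussian wave function with some eigenvalue in $[-\varrho,\varrho]$, and let $X_v=F^{-1}(\Phi(W_v))$. This process is typical. By \eqref{eq:orth},
\[b=\E(X_oW_o)=\E(X_o^{\rm s}W_o)\leq\sigma.\]
For uniform signs we have $b=\E|W_o|=\sqrt{2/\pi}$.

$(b)$ Suppose that $g=\mathbf 1_E(A)f$ is nonzero, and let $u=\sqrt n\,g/\|g\|$. Then
\[\frac{\|g\|}{\sqrt n}=\frac1n\langle f,u\rangle\leq\frac1n\sum_v|u(v)|.\]
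Theorem \ref{tfinite} applies to $u$. The functional $\E|X_o|$ is uniformly continuous on the compact set $\mathcal K$, and it is at most $\sqrt{2/\pi}$ on the Gaussian laws in $\mathcal K$. This proves the statement.
\end{proof}

\subsection{Higher moments and the $\bar d_2$-distance}
\begin{proof}[Proof of Corollary \ref{cor:mom}]
By Theorem \ref{tmain}, both $X$ and $X'$ are Gaussian.

$(a)$ The first statement is Wick's formula. Let $g_l$ be the coefficients of $g$ in the orthonormal Hermite basis, so that $g_1=\E[X_og(X_o)]$. The process $g(X)-g_1X$ is uncorrelated with $X$, and its covariance structure is $\sum_{l\geq2}g_l^2c_X^l$. The usual bound on spherical functions with eigenvalues in $[-\varrho,\varrho]$ gives $|c_X(v)|\leq(|v|+1)q^{-|v|/2}$. So this covariance structure is square summable. By \citet[Lemma 21]{BV}, the corresponding spectral measure is absolutely continuous.

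$(b)$ Let $f,g$ be the densities of $\mu_X,\mu_{X'}$ with respect to their sum $\kappa$, and let $Z$ be the Gaussian process with spectral measure $\kappa$. Then $(\sqrt f(A)Z,\sqrt g(A)Z)$ is an invariant coupling of $X$ and $X'$, whose $L^2$-distance at the root is $d_H(\mu_X,\mu_{X'})$. The reverse inequality is Proposition 9 $(a)$ of \citet{BV}.
\end{proof}

\subsection{Open questions}
\begin{enumerate}
\item In Theorem \ref{tfinite} the set $E$ is fixed before $n$ tends to infinity. Does the conclusion hold for all centered vectors spanned by an arbitrary collection of $\delta n$ eigenvectors of $G_n$?
\item On which nonamenable vertex-transitive graphs is every weak limit of factor of i.i.d.\ processes Gaussian, provided that its spectral measure is singular to that of the graph?
\item What is the best exponent in Theorem \ref{tquant}?
\end{enumerate}

\begin{thebibliography}{99}

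\bibitem[Austin(2025)]{Austin}
Austin, T. (2025). Annealed almost periodic entropy. arXiv:2507.08909.

\bibitem[Backhausz, Bordenave and Szegedy(2022)]{BBS}
Backhausz, \'A., Bordenave, C. and Szegedy, B. (2022). Typicality and entropy of processes on infinite trees. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 58}. Numbering as in arXiv:2102.02653.

\bibitem[Backhausz and Szegedy(2018)]{BS18}
Backhausz, \'A. and Szegedy, B. (2018). On large-girth regular graphs and random processes on trees. {\it Random Structures Algorithms} {\bf 53}, 389--416.

\bibitem[Backhausz and Szegedy(2019)]{BS19}
Backhausz, \'A. and Szegedy, B. (2019). On the almost eigenvectors of random regular graphs. {\it Ann. Probab.} {\bf 47}, 1677--1725.

\bibitem[Backhausz and Vir\'ag(2017)]{BV}
Backhausz, \'A. and Vir\'ag, B. (2017). Spectral measures of factor of i.i.d.\ processes on vertex-transitive graphs. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 53}, 2260--2278. Numbering as in arXiv:1505.07412.

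\bibitem[Bowen(2010)]{Bowen}
Bowen, L. (2010). The ergodic theory of free group actions: entropy and the $f$-invariant. {\it Groups Geom. Dyn.} {\bf 4}, 419--432.

\bibitem[Cs\'oka, Gerencs\'er, Harangi and Vir\'ag(2015)]{CGHV}
Cs\'oka, E., Gerencs\'er, B., Harangi, V. and Vir\'ag, B. (2015). Invariant Gaussian processes and independent sets on regular graphs of large girth. {\it Random Structures Algorithms} {\bf 47}, 284--303.

\bibitem[Dembo and McKenzie(2026)]{DM}
Dembo, A. and McKenzie, T. (2026). The Gaussian wave for graphs of finite cone type. arXiv:2603.04386.

\bibitem[Eldan and Mikulincer(2020)]{EM}
Eldan, R. and Mikulincer, D. (2020). Stability of the Shannon--Stam inequality via the F\"ollmer process. {\it Probab. Theory Related Fields} {\bf 177}, 891--922.

\bibitem[Foia\c s and Str\u atil\u a(1968)]{FS}
Foia\c s, C. and Str\u atil\u a, \c S. (1968). Ensembles de Kronecker dans la th\'eorie ergodique. {\it C. R. Acad. Sci. Paris S\'er. A} {\bf 267}, 166--168.

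\bibitem[Friedman(2008)]{Friedman}
Friedman, J. (2008). A proof of Alon's second eigenvalue conjecture and related problems. {\it Mem. Amer. Math. Soc.} {\bf 195}, no.\ 910.

\bibitem[Fujisaki, Kallianpur and Kunita(1972)]{FKK}
Fujisaki, M., Kallianpur, G. and Kunita, H. (1972). Stochastic differential equations for the non linear filtering problem. {\it Osaka J. Math.} {\bf 9}, 19--40.

\bibitem[Gamarnik and Sudan(2017)]{GS}
Gamarnik, D. and Sudan, M. (2017). Limits of local algorithms over sparse random graphs. {\it Ann. Probab.} {\bf 45}, 2353--2376.

\bibitem[Hayes(2018)]{Hayes}
Hayes, B. (2018). Polish models and sofic entropy. {\it J. Inst. Math. Jussieu} {\bf 17}, 241--275.

\bibitem[He, Huang and Wang(2026)]{HHW}
He, Y., Huang, J. and Wang, X. (2026). Bulk universality of random regular graphs. arXiv:2610.08127.

\bibitem[He, Huang and Yau(2025)]{HHY}
He, Y., Huang, J. and Yau, H.-T. (2025). Gaussian waves and edge eigenvectors of random regular graphs. Preprint.

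\bibitem[Lehec(2013)]{Lehec}
Lehec, J. (2013). Representation formula for the entropy and functional inequalities. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 49}, 885--899.

\bibitem[R\'enyi(1959)]{Renyi}
R\'enyi, A. (1959). On the dimension and entropy of probability distributions. {\it Acta Math. Acad. Sci. Hungar.} {\bf 10}, 193--215.

\end{thebibliography}

\end{document}
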